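# Borel summability and Virasoro conformal blocks

Claude

*Autonomous unpublished manuscript*

**Abstract.** *Virasoro conformal blocks with weights of the order of the central charge $c$ have a formal expansion in $1/c$. We prove that in any genus and channel, for small sewing parameters, this expansion is Borel summable and sums to the exact block, provided each exchanged state is the vacuum or has positive weight of order $c$. For the four-point vacuum block we also prove factorial divergence and compute the Borel singularities nearest to the origin. They are determined by the classical block of weight $-c/3$, as predicted by Benjamin, Collier, Maloney and Meruliya.*

## 1. Introduction

Correlation functions of two-dimensional conformal field theories are built from conformal blocks. These are power series $F(z)$ in the moduli of a Riemann surface, with coefficients rational in the central charge $c$ and in the conformal weights. When $c\to\infty$ with weights proportional to $c$, one expects, following Zamolodchikov [Z2], that $F$ is the exponential of a classical action of order $c$ times a power series in $1/c$. For the vacuum block this series is the graviton loop expansion of three-dimensional gravity.

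The exponential form was established order by order in $z$ for four points on the sphere in [BDK], and for more points and higher genus in [GH]. For the one-point torus block with small nome, the leading limit is proved in [DGP]. Convergence of classical blocks is studied in [Me], and convergence in $z$ at fixed $c$ in [GKRV] and [LF].

Less is known about the whole series in $1/c$. Its Borel transform has been studied for degenerate external fields, where explicit formulae exist [FKLW], [BCMM]. For general vacuum blocks, [BCMM] argues from an approximate recursion and from numerics that the coefficients grow factorially. That paper predicts that the growth is governed by saddles of negative weight $-m(m-1)c/6$, $m\ge2$, found in [FK]. Two questions arise: does the series really diverge in this way, and does it nevertheless determine the block?

We answer both affirmatively for small $z$. The method comes from the proof by Costin, Gallavotti, Gentile and Giuliani that certain Lindstedt series of KAM theory are Borel summable [CGGG]. We first fix the setting and the notion of summability, and then state the results.

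**1.1.** *The model.* Write
$$c=1+6Q^2,\quad Q=b+b^{-1},\quad \varepsilon=b^2=1/w,\quad h=\tfrac14(Q^2-a^2),$$
with $\operatorname{Re}b\ge0$. For $r,s\ge1$ let $a_{rs}=r/b+sb$, and let $h_{rs}$ be the corresponding weight.

The Verma module $V(h)$ has highest weight vector $v$. We identify its level $N$ with the space $U_N$ spanned by the *words* $L_{-n_1}\cdots L_{-n_k}v$ with $n_i\ge1$, $\sum n_i=N$. This space does not depend on $c,h$, and its dimension is the partition number $\operatorname{par}(N)$. Let $G$ be the bilinear form with $G(v,v)=1$ for which $L_{-n}$ is the transpose of $L_n$, and let $G_N$ be its restriction to $U_N$. Kac's formula [KR] reads
$$\det G_N=C_N\prod_{rs\le N}(h-h_{rs})^{\operatorname{par}(N-rs)},\tag{1.1}$$
with $C_N\neq0$ a number, and $V(h_{rs})$ has a singular vector at level $rs$. For $m=1,3$ let $W_m$ be the quotient of $V(h_{m1})$ by the submodule this vector generates. Thus $W_1$ is the vacuum module, and $W_3$ has weight $h_{31}=-2w-1\sim-c/3$.

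Consider a sphere with three marked points, Möbius local coordinates $y_i$, and a Verma module at each point. There is a unique trilinear form $\rho$ with $\rho(v,v,v)=1$ that satisfies the Ward identities. These say that $\rho$ is annihilated by every rational vector field regular off the three points, where $y_i^{n+1}\partial_{y_i}$ acts as $L_n$ on the $i$-th module. The values of $\rho$ on words are polynomials in $c$ and the weights.

Now take a finite trivalent graph with such a sphere at each vertex. Each external leg carries the vector $v$ of a Verma module. Each edge carries a Verma module or a module $W_m$; in the latter case we require that the forms $\rho$ pass to the quotient. The *conformal block* is
$$F(z,w)=\sum_{(N_e)}\prod_e z_e^{N_e}\ \Big(\bigotimes_{\rm vertices}\rho\Big)\Big(\bigotimes_e G_{N_e}^{-1}\otimes\bigotimes_{\rm legs}v\Big),\tag{1.2}$$
where $G_{N_e}^{-1}$ is the tensor inverse to the form on the module of the edge $e$. We put $|z|=\max|z_e|$. For any series in $z$, a subscript $n$ denotes its homogeneous part of degree $n$.

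We assume that every weight is a function of $\varepsilon$ such that $\varepsilon h$ is holomorphic at $0$, with value $\delta$ there. For an edge we put $\lambda=\sqrt{1-4\delta}$. On Verma edges we assume $\lambda\notin\mathbb Z\setminus\{0\}$.

**Proposition 1.** (cf. [BDK], [GH]) *As formal series in $z$,*
$$F(z,w)=e^{wf(z)}A(z,w),\tag{1.3}$$
*where $f(0)=0$ and every $A_n$ is holomorphic at $\varepsilon=0$.*

Expanding in $\varepsilon$ gives the *semiclassical series* $A\sim\sum_{k\ge0}A^{(k)}(z)\,\varepsilon^k$.

**1.2.** *Borel transforms.* The Borel transform of this series is
$$A_B(p)=\sum_{k\ge1}A^{(k)}\frac{p^{k-1}}{(k-1)!}.$$

**Definition 1.** *A function $A$, holomorphic for $\operatorname{Re}w>w_0$ and with asymptotic series $\sum A^{(k)}\varepsilon^k$, is Borel summable if:*

*(i) $A_B$ converges near $0$ and continues analytically to a neighborhood of $\mathbb R_+$;*

*(ii) $|A_B(p)|\le Ce^{w_0p}$ on $\mathbb R_+$;*

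*(iii) $A=A^{(0)}+\int_0^\infty e^{-pw}A_B(p)\,dp$ for $\operatorname{Re}w>w_0$.*

**Remark.** A function $g(w)$ holomorphic at infinity has the entire Borel transform
$$g_B(p)=\oint e^{pw}g(w)\,\frac{dw}{2\pi i},\tag{1.4}$$
where the contour is any positively oriented one on and outside which $g$ is holomorphic.

**1.3.** *Main results.*

**Proposition 2.** *Suppose that each edge carries either the vacuum module or a Verma module with $|\operatorname{Re}\lambda|<1$, as holds for every $\delta>0$. Then there are $r_0,w_0,\kappa,C>0$ with the following properties for $|z|<r_0$.*

*(i) The series $f$, $A$, $F$ converge, and $F\ne0$, for $\operatorname{Re}w>w_0$.*

*(ii) $A$ and $\log A$ are Borel summable. Their Borel transforms are holomorphic and bounded by $Ce^{w_0|p|}$ in the region*
$$\operatorname{dist}(p,\mathbb R_+)<\kappa\log(r_0/|z|).$$

Next consider the usual four-point block on the sphere, with cross-ratio $z$ and external weights $h_1,h_1,h_2,h_2$, in the channel where equal weights fuse. Each $h_i$ is of one of two types:

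- *light*: $h_i$ is a positive constant, and we put $\lambda_i=1$;
- *heavy*: $h_i=Q^2/4-\lambda_i^2/(4b^2)$, where $\lambda_i^2<1$ is a real constant.

Let $F=e^{wf}A$ be the block with $W_1$ on the edge, and $F^*=e^{wf^*}A^*$ the block with $W_3$. Define
$$S(z)=2\log z+\log\frac{N_1N_2}{432}+f(z)-f^*(z),\qquad N_i=(1+\lambda_i)^{1+\lambda_i}(1-\lambda_i)^{1-\lambda_i}>0,\tag{1.5}$$
with $N_i=4$ in the light case. Define also
$$\alpha=\sum_{i\ \rm light}(2h_i-\tfrac12)>-1,\qquad \tau(u)=-\sin\pi u\prod_{i\ \rm heavy}\sin\pi(1-\lambda_i)u .$$
On $\frac12+\mathbb Z$ the function $\tau$ is a finite sum of terms $\tau_\omega e^{\omega u}$, with $\tau_\omega\ne0$ and exponents distinct modulo $2\pi i$. The sum is not empty, since $\tau(\frac12)\ne0$. Let $\Omega$ consist of all representatives of the exponents of largest real part, with $\tau_{\omega+2\pi i}=-\tau_\omega$. For two light weights, $\Omega=i\pi(2\mathbb Z+1)$.

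**Proposition 3.** *There are $r_0,\psi_0>0$ such that the following holds for every $0<|z|<r_0$. The series $f^*$ and $A^{*(0)}$ converge, and $A^{*(0)}\neq0$. The radius of convergence of $A_B$ is*
$$D=\min_{\omega\in\Omega}|S(z)+\omega|=2\log(1/|z|)+O(1),$$
*and as $k\to\infty$*
$$A^{(k)}(z)=(-1)^{k-1}\,\Gamma(k+\alpha)\,\frac{\psi_0A^{*(0)}(z)}{z}\Big[\sum_{\omega\in\Omega,\ |S+\omega|=D}\frac{\tau_\omega}{(-S-\omega)^{k+\alpha}}+o(D^{-k})\Big].\tag{1.6}$$
*In particular, the semiclassical series of the vacuum block diverges.*

**Remark.** Up to a factor independent of $z$, one has $e^{-wS}=z^{-2w}e^{w(f^*-f)}$. This is the classical ratio of the block of weight $-c/3$ to the vacuum block. Hence (1.6) proves, in a sharper form, the large-order prediction (3.5)–(3.6) of [BCMM], with the saddle $m=2$.

The idea taken from [CGGG] is to treat two issues separately. Analyticity of the Borel transform near $\mathbb R_+$ comes from rough bounds that ignore cancellations. Divisors of size $1/n$ produce a growth $e^{Cn|\operatorname{Im}p|}$, and in a strip this is offset by exponential decay in $n$. Growth along $\mathbb R_+$ is controlled instead by analyticity in a half-plane $\operatorname{Re}w>w_0$. Here the level $n$ replaces the Fourier mode, the zeros of (1.1) replace the resonances, and $|z|^n$ provides the decay.

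Section 2 proves Proposition 1 in the form we need. The rough bounds are in Section 3. Sections 4 and 5 prove Propositions 2 and 3, and two auxiliary estimates are left to the Appendices. Below, $C,K,M$ denote constants independent of $n,z,w$.

## 2. Semiclassical series

Let $e(x)=\exp(\sum_{n\ge1}x_nL_{-n})v$. Its Taylor coefficients in $x$ form a basis of $V(h)$.

In the tensor product of two Verma modules, $v\otimes v$ is a highest weight vector for the sum of the central charges and the sum of the weights. The resulting module map sends $e(x)$ to $e(x)\otimes e(x)$. By uniqueness of $G$ and $\rho$, the series $G(e(x),e(y))$ and $\rho(e(x),e(y),e(x'))$ are therefore multiplicative under addition of the parameters. The coefficients of their logarithms are additive polynomials in the parameters, hence linear. So both series have the form $e^{\Phi/\varepsilon}$, where $\Phi$ has no constant term and has coefficients holomorphic at $\varepsilon=0$. For $G$,
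$$\Phi=\sum_ng_nx_ny_n+(\text{degree}\ge3),\qquad g_n=\varepsilon\Big(2nh+\frac{c}{12}(n^3-n)\Big)=\frac n2(n^2-\lambda^2)+O(\varepsilon).$$
On an edge carrying $W_m$ we set $x_m=y_m=0$. All remaining $g_n$ are then nonzero at $\varepsilon=0$.

Let $G^0$ be the form generated by $\exp(\sum g_nx_ny_n/\varepsilon)$. After rescaling $x,y$ by $\sqrt\varepsilon$, at each level we have
$$(G^0)^{-1}G=1+O(\sqrt\varepsilon).\tag{2.1}$$
In particular, on a $W_m$ edge the $\operatorname{par}(N)-\operatorname{par}(N-m)$ retained vectors of level $N$ have an invertible Gram matrix for small $\varepsilon$. They thus form a basis of that level of $W_m$.

We now use the replica trick. For $k\in\mathbb Z$, define $F^{[k]}$ by replacing each $G^{-1}$ in (1.2) with $((G^0)^{-1}G)^k(G^0)^{-1}$. Then $F^{[-1]}=F$. By (2.1) and the binomial series, each coefficient of $F^{[k]}$ in $z$ and $\sqrt\varepsilon$ is a polynomial in $k$. At each order in $z$, the order of the pole in $\varepsilon$ is bounded independently of $k$. Hence the coefficients of $\log F^{[k]}$ are polynomials in $k$ too.

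For $k\ge0$, the series $F^{[k]}$ is a Wick contraction of finitely many series $e^{\Phi/\varepsilon}$, with propagators $z_e^{n/(k+1)}\varepsilon/g_n$. Its logarithm is the sum over connected diagrams, finitely many at each order in $z$. A diagram contributes $\varepsilon^{\#\text{lines}-\#\text{vertices}}$ times a function regular at $0$, and connectedness makes the exponent at least $-1$.

So the coefficients of lower powers of $\varepsilon$ vanish for all $k\ge0$, and therefore also for $k=-1$. This proves Proposition 1. ∎

## 3. Bounds without cancellations

Fix $\Lambda\ge1$ and give a word of length $k$ the weight $\Lambda^k$. For $\xi\in U_N$, let $\|\xi\|$ be the minimum of $\sum|\text{coefficient}|\cdot\text{weight}$ over all expressions of $\xi$ as a combination of words. Then $\|L_{-n}\xi\|\le\Lambda\|\xi\|$. On $U_N\otimes U_N$ we use the projective tensor norm.

**Lemma 1.** *If $\xi_i\in V(h_i)$ has level $n_i$ and $\Lambda\ge n_i+|h_i|+|c|$ for $i=1,2,3$, then*
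$$|\rho(\xi_1,\xi_2,\xi_3)|\le C^{n_1+n_2+n_3}\|\xi_1\|\|\xi_2\|\|\xi_3\|,$$
*where $C$ depends only on the local coordinates.*

The proof is in Appendix A1. We also need the known fact [Os] that the poles of $G_N^{-1}$ are simple, in the form
$$\prod_{rs\le N}(h-h_{rs})\cdot G_N^{-1}\ \text{ is a polynomial in }h,\text{ holomorphic in }\varepsilon\ne0.\tag{3.1}$$
Indeed, for generic $\varepsilon$ the $h_{rs}$ are distinct. The kernel of $G_N$ at $h_{rs}$ has dimension at least $\operatorname{par}(N-rs)$, which is the order of the zero in (1.1). So the elementary divisors vanish at most to first order. Statement (3.1) asserts divisibility by $\det G_N$, whose leading coefficient in $h$ is constant, and therefore it extends to all $\varepsilon\ne0$.

**Lemma 2.** *Let $0<\gamma\le\frac14$ and $\Lambda\ge\max(N,|a|^2,|w|)$. Suppose that for both signs and all $rs\le N$,*
$$|a\pm a_{rs}|\ge\gamma|b|\quad(r\le3),\qquad |a\pm a_{rs}|\ge\gamma\,(r/|b|+s|b|)\quad(r>3).\tag{3.2}$$
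*Then $\|G_N^{-1}\|\le e^{K\Lambda}$, with $K$ depending only on $\gamma$.*

*Proof.* (a) *Free fields.* On the Fock space of $[J_m,J_n]=m\delta_{m+n,0}$, the operators
$$L_n=\tfrac12\sum_{k\ne0,n}J_kJ_{n-k}+\tfrac{i}{\sqrt2}(nQ-x)J_n\qquad(n\ne0)$$
generate a Virasoro action with central charge $c$. The Fock vacuum has weight $(Q^2-x^2)/4$ [KR]. Let $T_x$ be the induced map from $U_N$ to level $N$ of the Fock space.

Let $B$ be the normalized bilinear form for which $-J_{-n}$ is the transpose of $J_n$. Transposition sends $L_n$ at $x$ to $L_{-n}$ at $-x$, so
$$G(\xi,\xi')=B(T_x\xi,T_{-x}\xi').\tag{3.3}$$
Give the Fock space the Hilbert norm with $J_n^\dagger=\frac12J_{-n}$ for $n>0$. The form $B$ is diagonal on normalized monomials, with entry $(-2)^{-k}$ on a monomial with $k$ factors. Since $\operatorname{par}(N)\le2^N$,
$$\|G_N^{-1}\|\le4^N\|T_a^{-1}\|\,\|T_{-a}^{-1}\|.\tag{3.4}$$

(b) *A half-plane.* Let $\operatorname{Re}x\ge R:=2\sqrt\Lambda$. We use an operator familiar from the Calogero–Sutherland model [AMOS]:
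$$H=\sum_{n\ge1}L_{-n}J_n=-\frac i{\sqrt2}\sum_{n\ge1}(x+nQ)J_{-n}J_n+\sum_{k,l\ge1}\Big(\tfrac12J_{-k}J_{-l}J_{k+l}+J_{-k-l}J_kJ_l\Big).$$
With our norm the last sum is Hermitian. The operators $J_{-n}J_n=2J_n^\dagger J_n$ are nonnegative and add up to $N$ on level $N$, and $\operatorname{Re}Q\ge0$. Therefore, on level $N\ge1$,
$$|\operatorname{Im}\langle\chi,H\chi\rangle|\ge \frac{RN}{\sqrt2}\|\chi\|^2,\qquad \|J_nH^{-1}\|\le\frac1{R\sqrt N}.$$
The identity $\chi=\sum_{n\le N}L_{-n}J_nH^{-1}\chi$ shows inductively that $T_x$ is onto, hence invertible. It also shows that the norms $\sigma_N$ of $T_x^{-1}$ on level $N$ satisfy
$$\sigma_0=1,\qquad \sigma_N\le\frac{\Lambda}{R\sqrt N}\sum_{j<N}\sigma_j.$$
Thus
$$\|T_x^{-1}\|\le\prod_{j=1}^N\Big(1+\frac{\Lambda}{R\sqrt j}\Big)\le e^{\sqrt{\Lambda N}}\le e^{\Lambda}.\tag{3.5}$$

(c) *The other half-plane.* By (3.1) and (3.3), $\prod_{rs\le N}(x^2-a_{rs}^2)\,T_x^{-1}$ is a polynomial in $x$. By (3.5), the rational function $T_x^{-1}$ is bounded at infinity.

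For each point $x_0=\pm a_{rs}$ with $\operatorname{Re}x_0<R$, multiply $T_x^{-1}$ by $(x-x_0)/(x-x_0')$, where $x_0'$ is the mirror image of $x_0$ in the line $\operatorname{Re}x=R$. These factors have modulus $1$ on that line, so the product has norm at most $e^\Lambda$ for $\operatorname{Re}x\le R$. At $x=\pm a$ we have $|x-x_0'|\le|x-x_0|+3R$. Hence
$$\|T_{\pm a}^{-1}\|\le e^\Lambda\prod_{rs\le N}\prod_\pm\Big(1+\frac{6\sqrt\Lambda}{|a\pm a_{rs}|}\Big).$$

Fix $r\le3$ and a sign. The numbers $a\pm a_{rs}$ form an arithmetic progression of step $\pm b$, so the $j$-th smallest modulus is at least $\gamma|b|j$. With $y=6\sqrt\Lambda/(\gamma|b|)\le6\Lambda/\gamma$, these factors contribute at most
$$\prod_{j\le N}(1+y/j)=\binom{y+N}{N}\le2^{y+N+1}.$$
The factors with $r>3$ contribute at most $e^{12\pi\Lambda/\gamma}$, because
$$\sum_{rs\le N}\frac1{r/|b|+s|b|}\le\iint_{r,s>0,\ rs\le N}\frac{dr\,ds}{r+s}=\pi\sqrt N .$$
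Now (3.4) gives the claim. ∎

For an edge carrying $W_m$, consider the disk $a=a_{m1}+b\zeta$, $|\zeta|\le\frac18$. Suppose it contains none of the points $\pm a_{rs}$, $rs\le N$, apart from the one labelled $+a_{m1}$. Near the center write
$$G_N=G'+\zeta G''+\dots,\qquad G_N^{-1}=\zeta^{-1}G^-+G^\natural+\dots\tag{3.6}$$
By (1.1), $\ker G'$ is exactly the submodule defining $W_m$. The relations $G'G^-=0$ and $G^\natural G'+G^-G''=1$ show that $G^\natural$ projects onto the inverse form on $W_m$. So in (1.2) we may use $G^\natural$, which is the mean of $G_N^{-1}$ over $|\zeta|=\frac18$. It obeys the bound of Lemma 2 whenever (3.2) holds on that circle.

**Lemma 3.** *There are $\kappa\in(0,1)$ and $K$ such that, for $n\ge1$ and $|w|\ge n/\kappa$, the function $F_n$ is holomorphic in $w$ and*
$$|F_n(z,w)|\le|z|^ne^{K(n+|w|)}.\tag{3.7}$$
*Under the hypotheses of Proposition 2, the same holds for $\operatorname{Re}w\ge w_0$, with $w_0$ independent of $n$.*

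*Proof.* Take $\Lambda=C(n+|w|)$ with $C$ large. The number of terms of degree $n$ in (1.2) is polynomial in $n$. By Lemmas 1 and 2 it is therefore enough to check (3.2) for $rs\le n$, with a fixed $\gamma$.

We have $b(a_{rs}\pm a)=(r\pm ab)+s\varepsilon$. As $\varepsilon\to0$, the number $ab$ tends to $\lambda$ up to sign. On a $W_m$ edge, $ab=m+\varepsilon(1+\zeta)$.

On such an edge, the case $r=m$ with the minus sign gives $\varepsilon(s-1-\zeta)$. This has modulus at least $|\varepsilon|/8$ on the circle, and it vanishes in the disk only for $s=1$, $\zeta=0$.

In all other cases $|r\pm ab|\ge\gamma_0r$ for small $\varepsilon$, with $\gamma_0>0$ fixed.

- If $|w|\ge n/\kappa$, then $s|\varepsilon|\le\kappa$, and (3.2) follows for small $\kappa$.
- Under the hypotheses of Proposition 2, the numbers $r\pm ab$ lie in a fixed sector $|\arg|\le\pi/2-\eta$. If $\operatorname{Re}w\ge w_0$, then $\operatorname{Re}(s\varepsilon)>0$, so $|(r\pm ab)+s\varepsilon|\ge\sin(\eta/2)(\gamma_0r+s|\varepsilon|)$. ∎

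## 4. Borel summability

We first show that $f$ converges. Its value will be read off as the position of a logarithmic singularity in the Borel plane.

By Proposition 1, $F_n=\sum_{k\ge-n}F_{n,k}\varepsilon^k$. Cauchy's estimate on $|\varepsilon|=\kappa/n$, with (3.7), gives
$$|F_{n,k}|\le(M|z|)^n(n/\kappa)^k.$$
Define
$$X(z,p)=\sum_{n\ge0}\sum_{k\ge0}F_{n,k}\frac{p^k}{k!},\qquad Y(z,p)=\sum_{n\ge1}\sum_{j=1}^nF_{n,-j}\frac{(-1)^{j-1}(j-1)!}{p^j}.$$
On $|p|=2\kappa$ we have $|X_n|\le(e^2M|z|)^n$ and $|Y_n|\le(M|z|)^n$. So for $|z|\le1/(3e^2M)$ both series converge on this circle, and $|X-1|\le\frac12$.

Apply the same two linear operations to $\varepsilon^ke^{f/\varepsilon}$ in place of $F$. The first gives $(p+f)^k/k!$. The second gives
$$\sum_{l>k}\frac{f^l}{l!}\,\partial_p^l\Big(\frac{p^k\log p}{k!}\Big),$$
which is the polar part in $p$ of $\frac{(p+f)^k}{k!}\log(1+f/p)$.

By (1.3) and linearity, $Y-X\log(1+f/p)$ has no negative powers of $p$, at any order in $z$. Dividing by $X$ and taking the residue, we obtain
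$$f(z)=\oint_{|p|=2\kappa}\frac{Y(z,p)}{X(z,p)}\,\frac{dp}{2\pi i}.\tag{4.1}$$
Hence $f$ is holomorphic and bounded near $z=0$.

It follows that $|(e^{-wf})_n|\le(C|z|)^ne^{C|w|}$. So $A=Fe^{-wf}$ satisfies (3.7), with a larger $K$, on the domains of Lemma 3. Where $|w|\le n/\kappa$, this bound has the form $(M|z|)^n$. Since $A_n$ is holomorphic at $w=\infty$, the maximum principle extends that bound to $|w|\ge n/\kappa$. Thus, with a new $M$,
$$|A_n(z,w)|\le(M|z|)^n\qquad\text{for }|w|\ge n/\kappa.\tag{4.2}$$
So far the argument applies to every block of Section 1.1.

Under the hypotheses of Proposition 2, the bound (4.2) holds also for $\operatorname{Re}w\ge w_0$. Then $|A-1|\le\frac12$ there for $|z|\le1/(3M)$, which proves (i).

Decrease $\kappa$ so that $1/\kappa>w_0$. In (1.4) for $g=A_n$, take as contour the boundary of $\{|w|\le n/\kappa,\ \operatorname{Re}w\le w_0\}$. Let $p_0$ be the point of $\mathbb R_+$ nearest to $p$. Then
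$$|(A_n)_B(p)|\le\frac n\kappa\,\big(M|z|\,e^{|p-p_0|/\kappa}\big)^n\,e^{w_0p_0}.\tag{4.3}$$
If $r_0\le1/(4M)$, the series $\sum_n(A_n)_B$ converges in the region stated in (ii), with the stated bound.

For $\operatorname{Re}w>w_0$, Cauchy's formula gives
$$\int_0^\infty e^{-pw}(A_n)_B(p)\,dp=\oint\frac{A_n(z,w')}{w-w'}\,\frac{dw'}{2\pi i}=A_n(z,w)-A_n(z,\infty).$$
By (4.3) we may sum over $n$, which gives the integral representation of Definition 1. By Watson's lemma, $A$ has an asymptotic series with Borel transform $\sum_n(A_n)_B$. Termwise differentiation at $p=0$ identifies it with the semiclassical series.

Finally, comparison with the series $-\log\big(1-\sum_{j\ge1}(M|z|)^j\big)$ shows that $(\log A)_n$ satisfies (4.2), on the same domains, with $2M$ in place of $M$. So the same argument applies to $\log A$. This proves Proposition 2. ∎

## 5. Divergence for the vacuum block

We now push the contour in (1.4) across the outermost poles of $A_n$. Their residues produce the nearest singularities, and the rough bounds control the rest.

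**5.1.** *Quoted results.* We use two facts.

(V) The module $W_1$ is irreducible unless $-\varepsilon$ is a ratio of two coprime integers, both at least $2$ [FF], [GK].

(Z) Let $\mathcal F(h)$ be the four-point block with $V(h)$ on the edge, and write $h_i=(Q^2-a_i^2)/4$. For generic $b$,
$$\operatorname*{Res}_{h=h_{rs}}\mathcal F_n(h)=R_{rs}\,z^{rs}\mathcal F_{n-rs}(h_{rs}+rs),\qquad R_{rs}=\frac{P_{rs}(a_1)P_{rs}(a_2)}{2\prod'(j/b+kb)}.$$
The product $\prod'$ runs over $1-r\le j\le r$, $1-s\le k\le s$, omitting $(0,0)$ and $(r,s)$. Moreover
$$P_{rs}(a)=\prod_{j=1-r,\,3-r,\dots,\,r-1}\ \prod_{k=1-s,\,3-s,\dots,\,s-1}\tfrac14(2a+j/b+kb)(j/b+kb).$$
Up to normalization, $P_{rs}(a_i)$ is the value of $\rho$ on the singular vector and two highest weight vectors of weight $h_i$. The residue formula is due to Zamolodchikov [Z1], and we use the conventions of [CCY]. The numerator is established in [FF] and the denominator in [Ya].

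If $rs$ is odd, then $P_{rs}=0$. In particular $\rho$ passes to $W_1$ and $W_3$. In (3.6) both factors of $G^-$ lie in $\ker G'$, where the two forms $\rho$ are $O(\zeta)$. Hence $F_n=\mathcal F_n(0)$ and $F_n^*=\mathcal F_n(h_{31})$, whenever no other $h_{rs}$ with $rs\le n$ takes the same value.

**5.2.** *The outer poles.* Let $\kappa$ be such that Lemma 3 and (4.2) hold for both $F$ and $F^*$. Then $f^*$ and $A^{*(0)}=1+O(z)$ converge for small $z$. Put $\theta=\kappa/8$, and define $t_n\in\frac14+\frac12\mathbb Z$ by
$$(1-\theta)\,n/2\le t_n<(1-\theta)\,n/2+1/2 .$$

Let $n$ be large, $rs\le n$, and $|w|\ge t_n\ge3n/8$. For the vacuum edge,
$$(a\pm a_{rs})/b=(1\pm r)w+(1\pm s)+\zeta .$$
For $r>3$ this has modulus at least $\frac14(r|w|+s)$. For $r=3$, and for $r=2$ with the plus sign, it has modulus at least $1$. The remaining cases are
$$1-s+\zeta,\qquad -w+1-s+\zeta,\qquad 2w+1+s+\zeta .$$
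For $|w|=t_n$ and $|\zeta|\le\frac18$, the last two have modulus at least $\frac18$. The first is as in Lemma 3. So the proof of that lemma applies to all $F_j$ with $j\le n$, and it gives
$$|A_n(z,w)|\le(C|z|)^n\qquad\text{on }|w|=t_n.\tag{5.1}$$

Setting $\zeta=0$, we see that the poles of these $F_j$ in $|w|>t_n$ can lie only at negative integers and half-integers. The integers are excluded by (V).

Let then $w=-u$, with $u\in\frac12+\mathbb Z$ and $u>t_n$. Apart from $h_{11}$, the only $h_{rs}$ with $rs\le n$ that can vanish here is
$$h_{1s}=\frac{1-s}2+\frac{1-s^2}{4w},\qquad s=2u-1 .$$
Assume $s\le n$, since otherwise there is no pole. Then $n-s<\theta n+1\le\kappa u$.

By (3.1) and (Z), the function $(h-h_{1s})\mathcal F_n$ is jointly holomorphic near $(h,w)=(0,-u)$. At $w=-u$ we have $h_{1s}+s=h_{31}$. Since $n-s\le\kappa u$, the proof of Lemma 3 shows that no other Kac weight of level at most $n-s$ has this value. As $R_{31}=0$, the function $\mathcal F_{n-s}$ is jointly holomorphic at this point, with value $F^*_{n-s}(z,-u)$.

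Since $\partial_wh_{1s}=(u-1)/u$ at $w=-u$, we conclude that
$$\operatorname*{Res}_{w=-u}F_n=\nu_u\,z^{2u-1}F^*_{n-2u+1}(z,-u),\qquad \nu_u=-\frac u{u-1}R_{1s}.\tag{5.2}$$
The same formula holds with $n$ replaced by any $j\le n$, with $F^*_l=0$ for $l<0$.

At $w=-u$ the products in (Z) are
$$\prod{}'=\frac{(-1)^{s/2+1}}{\pi}\,\varepsilon^{2s-1}\,\Gamma(2u-1)\Gamma(2u)\Gamma(u-1)\Gamma(3u-1),$$
$$P_{1s}(a_i)=\frac{(-1)^{s/2}}{\pi}\,\varepsilon^s\,\Gamma(u)^2\,\Pi_i,\qquad \Pi_i=\frac{\Gamma((a_ib+1)u)}{\Gamma((a_ib-1)u+1)} .$$
Therefore
$$\nu_u=-\frac{\sin\pi u}{2\pi}\,\frac{\Gamma(u)^3\,\Pi_1\Pi_2}{\Gamma(2u-1)\Gamma(2u)\Gamma(3u-1)}.\tag{5.3}$$
As a check, $\nu_{3/2}=\frac35h_1h_2$ is the residue in $w$ of the familiar coefficient $2h_1h_2/c$ of $z^2$.

For a heavy weight, $a_ib=\lambda_i$, and the reflection formula gives
$$\Pi_i=\pi^{-1}\,\Gamma((1+\lambda_i)u)\,\Gamma((1-\lambda_i)u)\,\sin\pi(1-\lambda_i)u.$$
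For a light weight, $a_ib=\sqrt{(1+\varepsilon)^2-4h_i\varepsilon}$, so $(a_ib-1)u+1=2h_i+O(1/u)$ is holomorphic at $u=\infty$. Stirling's formula now gives
$$\nu_u=\tau(u)\Big(\frac{N_1N_2}{432}\Big)^u\psi(u),\qquad \psi(u)=\psi_0\,u^\alpha\,(1+o(1)),\quad\psi_0>0.\tag{5.4}$$
Here $\psi$ is holomorphic, with this asymptotic behavior, for large $u$ in a sector $|\arg u|\le\vartheta$.

**5.3.** *Summing the residues.* For all large $n$, move the contour in (1.4) for $A_n$ to $|w|=t_n$. By (5.1), the integrals over these circles have a sum that is holomorphic for
$$|p|<\tfrac2{1-\theta}\log(1/|z|)-C .$$

A given large $u$ contributes a residue exactly when $0\le n-2u+1\le j_u$, for some $j_u$ with $\lfloor\theta u\rfloor\le j_u\le\kappa u$. By (5.2), its total contribution to $A_B$ is
$$\nu_u\,z^{2u-1}e^{-pu}\sum_{j\le j_u}\big(e^{u(f-f^*)}A^*(z,-u)\big)_j .$$
By (4.2) for $A^*$, the $j$-th term of the last sum is at most $C^u(C|z|)^j$. This justifies the rearrangement for $p$ near $0$. By the Schwarz lemma, the sum equals
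$$e^{u(f-f^*)}\sum_{j\le\theta u}A_j^*(z,-u)+O\big(C^u|z|^{\theta u}\big).$$
The error terms contribute a function holomorphic for $|p|<(2+\theta)\log(1/|z|)-C$. The finitely many omitted values of $n$ and $u$ contribute entire functions. Using (5.4), for small $z$ we obtain
$$A_B(p)=\frac1z\sum_{j\ge0}\ \sum_{\substack{u\in\frac12+\mathbb Z\\ u\ge\max(u_0,\,j/\theta)}}\tau(u)\,\psi(u)\,A^*_j(z,-u)\,e^{-u(p-S)}+E(p),\tag{5.5}$$
where $u_0$ is a large constant and $E$ is holomorphic for $|p|<(2+\theta/2)\log(1/|z|)$.

Expand $\tau$ into exponentials and apply Lemma 4 of Appendix A2 to $\varphi(u)=\psi(u)A_j^*(z,-u)$. The vertex $U$ of the sector in that lemma satisfies $j/\kappa\le U\le C(j+1)$. So (4.2) applies, and we may take $\beta=C(M|z|)^j$. For small $z$ the resulting bounds are summable over $j$.

The exponents outside $\Omega$ give functions holomorphic up to a fixed distance beyond the vertical line containing $S+\Omega$. Hence there is $\eta>0$, independent of $z$, such that $A_B$ continues to the part of the above disk where $p-S-\omega\in\Delta_\eta$ for all $\omega\in\Omega$. Here $\Delta_\eta$ is the domain defined in Appendix A2. As $p\to S+\omega$ in this region,
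$$A_B(p)\sim\frac{\tau_\omega\,\psi_0\,A^{*(0)}(z)}{z}\,\frac{\Gamma(\alpha+1)}{(p-S-\omega)^{\alpha+1}}.\tag{5.6}$$

That vertical line has abscissa $-2\log(1/|z|)+O(1)$. The one or two points of $S+\Omega$ nearest to $0$ have $|\operatorname{Im}p|\le\pi$. So the circle $|p|=D$ meets the line at an angle $O(1/D)$, and passes beyond it by at most $O(1/D)$. For small $z$ both quantities are less than $\eta/2$.

Therefore $A_B$ is holomorphic in a disk of radius larger than $D$, except for an outward sector of opening less than $\pi$ at each of these points. By (5.6) the points are singular, so the radius of convergence is $D$.

On such a domain the transfer theorem [FS, Section VI.5] applies. It says that each singularity $\sim C(1-p/p_*)^{-\alpha-1}$ contributes $Cp_*^{-k}k^\alpha/\Gamma(\alpha+1)$ to the $k$-th Taylor coefficient, with total error $o(D^{-k}k^\alpha)$. Applying it to (5.6) gives (1.6), and Proposition 3 is proved. ∎

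## 6. Concluding remarks

(1) The cancellations between the terms of (1.2) enter the summability proof only through Proposition 1, which contains no estimate. Formula (4.1) and the maximum principle turn that qualitative statement into the bound (4.2).

(2) Proposition 2 holds equally with $6/c$ as expansion parameter. The substitution $c/6=w+13/6+1/w$ preserves the form of (4.2) and of its domains.

(3) The condition on $\lambda$ cannot simply be dropped. If $|\operatorname{Re}\lambda|>1$, then for one choice of sign the solutions $w\approx s/(\pm\lambda-1)$ of $h=h_{1s}$ enter every half-plane $\operatorname{Re}w>w_0$. For the four-point block with generic external weights they are poles of $F_s$.

(4) Both results concern small $z$. Nothing is claimed on the whole moduli space, where singularities may reach the positive $p$ axis; see the examples in [FKLW].

(5) Only the saddle $m=2$ has been identified. Reaching the saddles $m\ge3$ of [BCMM] would require moving the contour into a region where several families of Kac zeros overlap. This remains open.

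## Appendix A1. Three-point forms

We prove Lemma 1. First we show that, for $\xi$ of level $N$ and $\Lambda\ge N+|h|+|c|$,
$$\|L_m\xi\|\le3e^{3m}\Lambda\|\xi\|\qquad(m\ge0).\tag{A1.1}$$
This is clear for $m=0$. For $m\ge1$, commute $L_m$ to the right through a word. Each resulting term arises as follows.

The moving generator $L_{m'}$, with $m'\le m$, first absorbs $k\ge0$ letters $L_{-n}$ with $n<m'$. Each absorption gives a coefficient at most $2m$ and shortens the word by one letter. There are at most $N^k/k!$ choices of these letters.

The generator then stops at a letter with $n\ge m'$. If $n>m'$, it changes that letter, with coefficient at most $2n$. If $n=m'$, it replaces the letter by a scalar of modulus at most $3m^2n\Lambda$. In both cases the weighted contribution is multiplied by at most $3m^2n$.

The indices $n$ of all the letters add up to $N$. So the total factor is at most $3m^2Ne^{2mN/\Lambda}$, which gives (A1.1).

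Next let $y$ be the coordinate at the first marked point, and let $n\ge1$. Add to $y^{1-n}\partial_y$ the combination of $y\partial_y$ and $y^2\partial_y$ that makes it vanish at the other two points. The Ward identity for this vector field reads
$$\rho(L_{-n}\xi_1,\xi_2,\xi_3)=\sum_{i=1}^3\sum_{m\ge0}d_{nim}\,\rho(\dots,L_m\xi_i,\dots).$$
Cauchy's estimates give $|d_{nim}|\le C_0^{n+m}$ for some $C_0\ge1$. The same holds at the other two points.

Take $C=2e^3C_0$ and argue by induction on the total level. It suffices to bound $\rho$ on words, in terms of their weights. By (A1.1) and the inductive hypothesis, the right-hand side is at most the required bound times
$$9\sum_{m\ge0}e^{3m}(C_0/C)^{n+m}\le18\,C_0/C<1 .$$
This closes the induction. ∎

## Appendix A2. Sums over half-integers

The following is a form of Lindelöf's continuation theorem [Li], with explicit bounds. Let
$$\Delta_\eta=\{y:\ \operatorname{Re}y>-\eta,\ \ y\notin2\pi i\mathbb Z,\ \ |\arg(y-2\pi ik)|<\tfrac\pi2+\eta\ \text{ for all }k\in\mathbb Z\}.$$

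**Lemma 4.** *Let $U$ be a positive integer, $0<\vartheta<1$ and $\alpha>-1$. Let $\varphi$ be holomorphic on the closed sector $|\arg(u-U)|\le\vartheta$. Suppose that $|\varphi(u)|\le\beta|u|^\alpha$ there, and that $u^{-\alpha}\varphi(u)\to\ell$ at infinity. Then*
$$\Psi(y)=\sum_{u\in\frac12+\mathbb Z,\ u>U}\varphi(u)e^{-uy}$$
*continues analytically to $\Delta_{\vartheta/2}$. In that domain,*
$$|\Psi(y)|\le C\beta e^{CU}|y|^{-\alpha-1}\quad(|y|\le4),\qquad \lim_{y\to0}y^{\alpha+1}\Psi(y)=\Gamma(\alpha+1)\,\ell,$$
*with $C$ depending only on $\alpha$ and $\vartheta$.*

*Proof.* For $y>0$, the residue theorem gives
$$\Psi(y)=\int_U^\infty\varphi(u)e^{-uy}\,du-\sum_\pm\int_U^{U+e^{\pm i\vartheta}\infty}\frac{\varphi(u)e^{-uy}}{1+e^{\mp2\pi iu}}\,du .$$
The last two integrals converge for $|\operatorname{Im}y|\le3\pi/2$ and $\operatorname{Re}y\ge-\tan\vartheta$. They are bounded there by $C\beta e^{CU}$ when $|y|\le4$.

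The first integral continues to $|\arg y|\le(\pi+\vartheta)/2$ by rotating its ray within the sector. Rescaling the integration variable by $|y|$ gives the stated bound, and dominated convergence gives the limit.

The relation $\Psi(y+2\pi i)=-\Psi(y)$ completes the continuation. ∎
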